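\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm,fullpage}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{mainthm}{Theorem}
\renewcommand{\themainthm}{\Alph{mainthm}}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\nrm}[1]{\Vert#1\Vert}
\newcommand{\rd}{\partial}
\newcommand{\nb}{\nabla}
\newcommand{\bbR}{\mathbb R}
\newcommand{\eps}{\varepsilon}
\newcommand{\calL}{\mathcal L}
\newcommand{\calQ}{\mathcal Q}
\DeclareMathOperator{\curl}{curl}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\diag}{diag}

\begin{document}

\title{The inhomogeneous Euler equations under reflection symmetry: singularity formation in the plane}
\author{Claude}
\date{Autonomous unpublished manuscript}
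\maketitle

\begin{abstract}
We prove that the 2D incompressible Euler equations with variable density, posed on $\bbR^2$ without any force, have finite-energy solutions which blow up in finite time. The solutions lie in the well-posedness class $H^{2+\alpha}\subset C^{1,\alpha}$ for a small $\alpha>0$. The initial density is smooth and arbitrarily close to $1$. The initial velocity is compactly supported and smooth away from one point. The density gradient grows like $(T-t)^{-2}$, and the time integral of the maximum of the vorticity diverges.
\end{abstract}

\tableofcontents

\section{Introduction}

The density $\rho>0$, velocity $u$ and pressure $p$ of an ideal incompressible fluid in $\bbR^2$ satisfy
\begin{equation}\label{eq:IE}
\left\{
\begin{aligned}
&\rd_t\rho+u\cdot\nb\rho=0,\\
&\rho(\rd_tu+u\cdot\nb u)+\nb p=0,\\
&\nb\cdot u=0.
\end{aligned}
\right.
\end{equation}
Write $a=\rd_tu+u\cdot\nb u$ for the acceleration. The vorticity $\omega=\curl u$ then obeys
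\begin{equation}\label{eq:vort}
\rd_t\omega+u\cdot\nb\omega=-\rho^{-1}\nb^\perp\rho\cdot a .
\end{equation}
For constant density the right side vanishes, and classical solutions are global. For variable density, the local theory goes back to \cite{Mar,BV} and was carried out in Sobolev, H\"older and Besov spaces in \cite{Dan,DF}. Danchin and Fanelli \cite{DF} also proved that the lifespan tends to infinity as the density tends to a constant. Whether these local solutions are global has been an open problem. We show that in general they are not.

\subsection{Reflection Symmetry}

A related use of symmetry appears in the work of Elgindi and Jeong \cite{EJ} on the 3D Euler equations; see also \cite{EJB}. They impose reflections which reduce the velocity gradient at one point to a few parameters. They solve explicitly for the resulting affine flow, and then cut that flow off. The point they use is the vertex of a fundamental domain.

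A vertex is not suitable for \eqref{eq:IE}. The particle located there is at rest, so the source in \eqref{eq:vort} vanishes on it. We therefore keep a single mirror and follow a particle which accelerates along it.

\begin{definition}\label{def:marked}
A \emph{marked solution} is a solution of \eqref{eq:IE} on $[0,T]$ with $\rho-1,u\in C([0,T];H^s)$ for all $s$, together with a point $x_*\in\{x_1=0\}$ and a constant $g_0>0$, such that:
\begin{itemize}
\item $u_1$ is odd in $x_1$, while $u_2$ and $\rho$ are even in $x_1$;
\item the function $\sigma:=g_0(\rho-1)$ satisfies $\sigma(0,x_*)=0$ and $\nb\sigma(0,x_*)=e_2$.
\end{itemize}
Let $x_*(t)$ be the trajectory of $x_*$. We define the \emph{clock} $\tau$ and two further functions of time by
\[
\tau(t)=\int_0^t\rd_1u_1(t',x_*(t'))\,dt',\qquad \gamma=e^{\tau/2},\qquad q(t)=a_2(t,x_*(t))/g_0 .
\]
\end{definition}

The parity conditions are propagated by uniqueness. They force $\nb u$ and $\nb a$ to be diagonal on the mirror. Differentiating the equations, we find that at $x_*(t)$
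\begin{equation}\label{eq:jet}
\rho=1,\quad \nb\sigma=\gamma^2e_2,\quad \nb u=A:=\diag(\tau',-\tau'),\quad \nb a=A'+A^2,\quad \nb(\rho a)=\nb a+q\gamma^2e_2\otimes e_2 .
\end{equation}
It thus suffices to make the clock unbounded in finite time. The cone in \cite{EJ} is narrow enough that the corresponding parameters solve a closed ODE. With one mirror the clock is instead determined by the surrounding fluid, and we shall drive it by cutting off explicit solutions at infinitely many scales.

\subsection{Main Results}

We use the following standard form of the local theory.

\begin{theorem}[{see \cite{BV,Dan}}]\label{thm:lwp}
Let $s>2$, $\rho_0-1,u_0\in H^s(\bbR^2)$, $\inf\rho_0>0$ and $\nb\cdot u_0=0$. Then \eqref{eq:IE} has a unique maximal solution with $\rho-1,u\in C([0,T^*);H^s)$ and $\nb p\in C([0,T^*);L^2)$. If $T^*<\infty$, then the $H^s$ norm of $(\rho-1,u)$ is unbounded on $[0,T^*)$. Higher Sobolev regularity of the data persists on $[0,T^*)$.
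\end{theorem}

\begin{mainthm}[Finite-time singularity formation]\label{thm:A}
There is $\alpha\in(0,1)$ with the following property. For every $\eta>0$ and $m\in\mathbb N$ there are data $(\rho_0,u_0)$ such that
\begin{enumerate}
\item $\rho_0-1\in C_c^\infty(\bbR^2)$;
\item $u_0\in H^{2+\alpha}(\bbR^2)$ is divergence-free, compactly supported, and $C^\infty$ away from one point;
\item $\nrm{\rho_0-1}_{C^m}+\nrm{u_0}_{H^{2+\alpha}}\le\eta$,
\end{enumerate}
and the $H^{2+\alpha}$ solution of \eqref{eq:IE} has a finite maximal time of existence $T$.
\end{mainthm}

\begin{mainthm}[Rate of blow-up]\label{thm:B}
For each of these solutions there is $C>0$ such that, for $0\le t<T$,
\[
\frac{1}{C(T-t)^2}\le\nrm{\nb\rho(t)}_{L^\infty}\le\frac{C}{(T-t)^2},\qquad \nrm{\nb u(t)}_{L^\infty}\le\frac{C}{T-t},\qquad \nrm{\nb p(t)}_{L^\infty}\le C .
\]
Moreover, $\int_0^T\nrm{\omega(t)}_{L^\infty}dt=\infty$.
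\end{mainthm}

\begin{remark}\leavevmode
\begin{itemize}
\item Since $\nb\rho$ becomes unbounded, the solutions cannot be continued in any class of Lipschitz functions. In particular, global well-posedness fails in $C^{1,\alpha}\cap L^2$ and in the endpoint space $B^1_{\infty,1}\cap L^2$ of \cite{DF}.
\item The singularity is caused by the inhomogeneity: the same $u_0$ with $\rho_0\equiv1$ gives a global solution.
\item By restriction, both theorems hold in the half-plane with the slip condition.
\item The exponent $\alpha$ is very small. We do not obtain blow-up from a $C^\infty$ initial velocity.
\end{itemize}
\end{remark}

\subsection{Ideas of the proof}

\noindent(1) Driving the clock (Sections \ref{sec:expansion} and \ref{sec:clock})

\medskip\noindent
The marked particle accelerates towards heavier fluid. Short waves near it are therefore Rayleigh--Taylor unstable, with growth rate up to about $\gamma$. We add a small packet of such waves, which we call a layer. It grows from a tiny seed and advances the clock by a fixed small amount $\delta$. This raises $\gamma$ for the next layer, whose length scale is smaller by the fixed factor $\delta^2$.

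The wave vectors of a layer are nearly horizontal at early times, so that it grows at almost the maximal rate. They are nearly vertical at late times, so that the clock moves slowly: $\tau'\ll\gamma$.

\medskip\noindent(2) Cutting off (Sections \ref{sec:cutoff} and \ref{sec:blowup})

\medskip\noindent
Let $P(t)=\exp(-\int_t^T\gamma)$. Since $\tau'\ll\gamma$, every geometric loss is a small power of $P^{-1}$. A layer has size at most $\delta P^{0.9}$, and the error it leaves in the equation has size $\delta^2P^{3/2}$. No perturbation grows faster than $P^{1.3}$. Hence the error in the solution is $O(\delta^2P^{3/2})$, uniformly in the number of layers. This uniformity permits a fixed ratio of scales, which gives $\alpha>0$. We compare consecutive solutions particle by particle, so that the iteration loses no derivatives.

\subsubsection*{Other blow-up results}

The closest result is that of C\'ordoba, La\'in-Sanclemente and Mart\'inez-Zoroa \cite{CLM2}. They prove blow-up for \eqref{eq:IE} with an external force, bounded in $C^{1,\alpha}$ for $\alpha<\sqrt{4/3}-1$, starting from their forced Boussinesq solutions \cite{CLM1}. To our knowledge, Theorem \ref{thm:A} is the first blow-up result for \eqref{eq:IE} in two dimensions without a force.

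For the homogeneous 3D equations, blow-up was proved in $C^{1,\alpha}$ by Elgindi \cite{E}, and recently for smooth data; see \cite{OAI,ABC,Zh}. For the Boussinesq system, which has a prescribed gravity and a constant-coefficient pressure, $C^{1,\alpha}$ blow-up is due to Chen and Hou \cite{CH} with a boundary and to Elgindi and Pasqualotto \cite{EP} without one.

Several ingredients of the proof come from earlier work. The use of the Rayleigh--Taylor instability to drive a singularity is from \cite{EP}. Building a singularity from infinitely many separated scales is the method of C\'ordoba, Mart\'inez-Zoroa and Zheng \cite{CMZ}. Plane waves on affine flows are classical \cite{CC}. Controlling quadratic errors by an almost sharp linear growth rate is standard in the theory of nonlinear instability \cite{GS,Gr,HG}. That Lagrangian variables avoid the loss of derivatives goes back to \cite{EM}.

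\subsubsection*{Organization of the paper}

Section \ref{sec:expansion} derives the equations for a perturbation and solves them on an affine flow. Section \ref{sec:clock} studies the resulting ODE. Section \ref{sec:cutoff} adds one layer to an exact solution. Section \ref{sec:blowup} iterates this step and proves both theorems.

\subsubsection*{Notations}

\begin{itemize}
\item $\ell^\perp=(-\ell_2,\ell_1)$, $\curl f=\rd_1f_2-\rd_2f_1$, and $\{f,g\}=\rd_1f\rd_2g-\rd_2f\rd_1g$. Tensors carry the Euclidean norm.
\item We fix, in this order, a large absolute constant $S$, a large $M$, and a small $\delta>0$. We set
\[
R=S^2,\quad \eps=M^{-1/2},\quad T=2M,\quad T_j=Me^{-jS/2},\quad t_j=T-T_j\ \ (j\ge0),\quad t_{-1}=0 .
\]
\item In Sections \ref{sec:expansion}--\ref{sec:blowup}, the constants $C,c,c_0$ are absolute and $C_S$ depends on $S$. Unless stated otherwise, constants implicit in $\lesssim$ depend only on $S$ and $M$.
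\item Given a clock $\tau$, we always write $\gamma=e^{\tau/2}$ and $P(t)=\exp(-\int_t^T\gamma)$.
\end{itemize}

\section{An expansion around the marked particle}\label{sec:expansion}

\subsection{Comparing two solutions}

Let $(\rho,u)$ and $(\tilde\rho,\tilde u)$ be smooth solutions with the same initial density, and with flows $X$ and $\tilde X$. Put
\[
\Phi=\tilde X\circ X^{-1}=\mathrm{id}+\xi,\qquad D=\rd_t+u\cdot\nb,\qquad v=D\xi,\qquad b=Dv .
\]
Then $\Phi$ preserves area, $\xi(0)=0$, and
\begin{equation}\label{eq:compose}
\tilde\rho\circ\Phi=\rho,\qquad \tilde u\circ\Phi=u+v,\qquad \tilde a\circ\Phi=a+b .
\end{equation}

\begin{lemma}\label{lem:diff}
We have $\calL(\xi,v,b)=\calQ$, where
\begin{align*}
\calL_1&=\curl(\rho b)+\textstyle\sum_j\{\rho a_j,\xi_j\},\\
\calL_2&=\dv b+\{a_1,\xi_2\}+\{\xi_1,a_2\}+2\{u_1,v_2\}+2\{v_1,u_2\},\\
\calQ_1&=-\textstyle\sum_j\{\rho b_j,\xi_j\},\qquad \calQ_2=-\{b_1,\xi_2\}-\{\xi_1,b_2\}-2\{v_1,v_2\}.
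\end{align*}
\end{lemma}

\begin{proof}
Every solution satisfies $\curl(\rho a)=0$ and $\dv a=-2\det\nb u$. In terms of brackets,
\[
\textstyle\sum_j\{\rho a_j,x_j\}=0,\qquad \{a_1,x_2\}+\{x_1,a_2\}+2\{u_1,u_2\}=0 .
\]
The bracket commutes with composition by $\Phi$. Compose these identities for $(\tilde\rho,\tilde u)$ with $\Phi$, use \eqref{eq:compose}, and subtract the identities for $(\rho,u)$.
\end{proof}

\subsection{Explicit solutions on an affine flow}

Let $(\rho,u)$ be a marked solution, and let $f^\natural$ denote the affine Taylor polynomial of $f$ at $x_*(t)$. Set $D^\natural=\rd_t+u^\natural\cdot\nb$. Define $\calL^\natural$ from $\calL$ by replacing $u,a,\rho a$ with $u^\natural,a^\natural,(\rho a)^\natural$, and $\curl(\rho b)$ with $\curl b$.

\begin{lemma}\label{lem:wave}
Let $\ell(t)=(\ell_1e^{-\tau},\ell_2e^{\tau})$ with $\ell_1\ell_2\neq0$, and put
\[
\lambda=\ell_2^2/\ell_1^2,\qquad m=e^{-2\tau}+\lambda e^{2\tau},\qquad \beta=(1+\lambda e^{4\tau})^{-1/2}.
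\]
Suppose that $y(t)$ solves
\begin{equation}\label{eq:ode}
(my')'=q\gamma^2\beta^2\,my .
\end{equation}
Then $\xi=y\,\ell^\perp e^{i\ell\cdot(x-x_*(t))}$ satisfies $\calL^\natural(\xi,D^\natural\xi,(D^\natural)^2\xi)=0$.
\end{lemma}

\begin{proof}
The operator $D^\natural$ annihilates the exponential, and $(\ell^\perp)'=A\ell^\perp$. Let $H=A'+A^2$. The amplitudes of $v$ and $b$ are $(y'+yA)\ell^\perp$ and $(y''+2y'A+yH)\ell^\perp$. We drop the common factor $ie^{i\ell\cdot(x-x_*(t))}$ and use \eqref{eq:jet}.

In $\calL^\natural_2$, the term $\dv b$ gives $\ell_1\ell_2\big((H_{22}-H_{11})y-4\tau'y'\big)$. The brackets with $a$ give $\ell_1\ell_2(H_{11}-H_{22})y$, and those with $u$ give $4\ell_1\ell_2\tau'y'$. The sum is zero.

In $\calL^\natural_1$ the terms containing $H$ cancel. What remains is $(|\ell|^2y')'-q\gamma^2\ell_1^2e^{-2\tau}y$, which vanishes by \eqref{eq:ode}.
\end{proof}

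\section{Estimates for the clock}\label{sec:clock}

\subsection{Profiles}

\begin{definition}
Let $\tau\in C^2([0,T])$ with $\tau(0)=0$. Its \emph{stage} is $k=\lfloor\tau(T)/S\rfloor$. We call $\tau$ \emph{admissible} if
\begin{gather}
0\le\tau'\le\eps\gamma,\qquad |\tau''|\le\eps\gamma^2,\label{eq:C1}\\
\tau(t_j)\ge jS-1,\qquad \tau(t_j+T_j/2)\le jS+1\qquad(0\le j\le k).\label{eq:C2}
\end{gather}
Let $\lambda_k=(M/R)^2e^{-4kS}$. A \emph{profile} of $\tau$ is the solution of \eqref{eq:ode} with $y(0)=0$ and $y(T)=1$, for some $\lambda\in[\lambda_k,2\lambda_k]$ and some continuous $q$ with $|q-1|\le0.01$.
\end{definition}

If $y(0)=0$ and $y'(0)>0$, then $my'$ is increasing. So profiles exist and are strictly increasing. From \eqref{eq:C1} we get
\begin{equation}\label{eq:geom}
e^{\tau(T)-\tau(t)}\le P^{-\eps},\qquad \frac1{\gamma(t)}\le\frac1{\gamma(T)}+T-t,\qquad P(t)\le\frac1{1+(T-t)\gamma(T)} .
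\end{equation}

\begin{lemma}\label{lem:profile}
Let $y$ be a profile of an admissible clock of stage $k$.
\begin{enumerate}
\item[(a)] $y'\le(2\gamma\beta+1/t)\,y$.
\item[(b)] $|(\lambda\rd_\lambda)^i\rd_t^jy|\lesssim_i\gamma^jP^{0.92}$ for $i\ge0$ and $0\le j\le2$. Also $y'\gtrsim\gamma P^{1.05}$.
\item[(c)] Let $0\le j\le k$ and $\beta_j=\min\{1,(R/M)e^{2(k-j)S}\}$. If $|\tau-jS|\le1$ on $[t,t']$, then
\[
y(t)\le e\cdot\exp\big(-c_0M\beta_j(t'-t)/T_j\big)\,y(t').
\]
\end{enumerate}
\end{lemma}

\begin{proof}
We have $m'/m=2\tau'(1-2\beta^2)$ and $\beta'/\beta=-2\tau'(1-\beta^2)$. With $\nu=\gamma\beta$, the function $z=y'/y$ solves
\[
z'=q\nu^2-z^2-2\tau'(1-2\beta^2)z .
\]

(a) Note that $\tau'\beta^2\le\eps\nu$. As $t\to0$ we have $z=1/t+\tau'(2\beta^2-1)+o(1)$, so $z<2\nu+1/t$ initially. At a time where $z=2\nu+1/t$,
\[
(z-2\nu-1/t)'=(q-4)\nu^2+\tau'\nu(4\beta^2-1)-\frac{4\nu-2\tau'(2\beta^2-1)}{t}<0 .
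\]
So equality is never reached.

(b) Let $j_0=\lceil\log M\rceil$. Put $\bar t=t_{k-j_0}$ if $k\ge j_0$, and $\bar t=0$ otherwise. By \eqref{eq:C2}, $\beta^2\ge0.9$ for $t<\bar t$. Since $\tau<(k+1)S$, we also have $P(\bar t)\gtrsim1$, and $\beta\gtrsim1$ on $[0,T]$. Set
\[
Lh=h''+2\tau'(1-2\beta^2)h'-q\gamma^2\beta^2h,\qquad W=\min\{1,(P/P(\bar t))^{0.92}\}.
\]
For $t<\bar t$ we have $LW=(0.92^2-q\beta^2+O(\eps))\gamma^2W\le-c\gamma^2W$. For $t>\bar t$ we have $LW=-q\gamma^2\beta^2$. At $\bar t$ the derivative of $W$ jumps downwards. Hence $-LW\gtrsim\gamma^2W$.

By the maximum principle, the conditions $h(0)=0$, $|h(T)|\le1$ and $|Lh|\le\gamma^2W$ imply $|h|\lesssim W$. On intervals of length $1/\gamma$, both $\gamma$ and $W$ vary by bounded factors. Interpolation on such intervals then gives $|h'|\lesssim\gamma W$ and $|h''|\lesssim\gamma^2W$. All the derivatives $(\lambda\rd_\lambda)^i\beta^2$ are bounded, so we may apply this successively to $h=(\lambda\rd_\lambda)^iy$. This proves the upper bounds.

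For the lower bound, $Y=y+y'/\gamma$ satisfies $Y'\le1.05\gamma Y$ and $Y(T)\ge1$. Therefore $Y\ge P^{1.05}$. The function $w=z/\gamma$ starts from $+\infty$ and satisfies $w'\ge\gamma(q\beta^2-w^2-3\eps w)$. Since $\beta\gtrsim1$, this gives $w\gtrsim1$, and so $y'\gtrsim\gamma Y$.

(c) On $[t,t']$ the function $m$ varies by a factor at most $e^4$, and $\nu\ge cM\beta_j/T_j$. Integrate \eqref{eq:ode} twice and use $y'\ge0$. This shows that $y$ increases by a factor at least $1+c(M\beta_j\Delta/T_j)^2$ on each subinterval of length $\Delta$. Choose $\Delta$ so that this factor is $e$, and iterate.
\end{proof}

\subsection{Adding profiles to the clock}

\begin{proposition}\label{prop:clock}
Let $\tau_0,\dots,\tau_N$ be admissible, with $\tau_0'\le M^{-2}$ and $|\tau_0''|\le M^{-2}$. Let $\tau_{N+1}\in C^2([0,T])$ vanish at $0$. Suppose that for each $n\le N$ there is an average $\bar y_n$ of profiles of $\tau_n$ such that
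\begin{equation}\label{eq:incr}
\tfrac12\delta\bar y_n'\le\tau_{n+1}'-\tau_n'\le2\delta\bar y_n',\qquad |\tau_{n+1}''-\tau_n''-\delta\bar y_n''|\lesssim\delta^2\gamma_n^2P_n^{0.9}.
\end{equation}
Then $\tau_{N+1}$ is admissible, and
\begin{equation}\label{eq:sum}
\sum_{n\le N}\delta\gamma_nP_n^{0.9}\le C\gamma_N,\qquad P_N\le2P_{N+1},\qquad P_N(t)\le\frac{e^{-N\delta/4}}{T-t}.
\end{equation}
\end{proposition}

\begin{proof}
\emph{(i) Proof of \eqref{eq:sum}.} The clocks increase with $n$, and $G_n=\gamma_n(T)$ satisfies $e^{\delta/4}\le G_{n+1}/G_n\le e^\delta$. The third bound now follows from \eqref{eq:geom}.

In the first bound, the terms with $(T-t)G_n\ge1$ contribute at most $\gamma_N\sum\delta((T-t)G_n)^{-0.9}\le C\gamma_N$. If $n'$ is the largest remaining index, the other terms contribute at most $CG_{n'}\le2C\gamma_{n'}(t)$.

The second bound holds because $\int_0^T(\gamma_{N+1}-\gamma_N)\lesssim\delta\int_0^T\gamma_NP_N^{0.92}\lesssim\delta$.

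\medskip\noindent\emph{(ii) The upper bounds in \eqref{eq:C2}.} Let $k$ be the stage of $\tau_N$. Each stage contains at most $3S/\delta$ indices, and the first clock of stage $j$ is at most $jS+\frac14$. Let $h_j$ be the sum of the increments $\tau_{n+1}-\tau_n$ made so far in stage $j$. We claim that after $s/\delta$ of these increments,
\begin{equation}\label{eq:front}
h_j(t)\le B_s(t):=\tfrac12\exp\big(12s-c_0R(T-t)/T_j\big)\qquad\text{on }[t_j,T].
\end{equation}
Assume this for some $s$, and define $t'$ by $B_s(t')=\frac12$. The current clock satisfies $|\tau-jS|\le1$ on $[t_j,t']$. By Lemma \ref{lem:profile}(c), its profiles obey $y\le2eB_s$ on that interval. The same bound is trivial for $t\ge t'$. The next increment is therefore at most $4e\delta B_s\le B_{s+\delta}-B_s$, which proves \eqref{eq:front}. Since $s\le3S$ and $R=S^2$, we get $h_j(t_j+T_j/2)\le\frac14$.

Now let $y$ be a profile from a stage $i>j\ge-1$, with its numbers $\beta_l$. Apply Lemma \ref{lem:profile}(c) on each interval $[t_l,t_l+T_l/2]$ with $j<l\le i$. Since $M\beta_l\ge S^2$, we obtain
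\begin{equation}\label{eq:past}
y(t_{j+1})\le e^{-S(i-j)}\exp(-c_0M\beta_{j+1}/4).
\end{equation}
Hence $\sum_{i>j}h_i(t_{j+1})\le\sum_{i>j}6Se^{-S(i-j)}\le\frac14$. As $t_j+T_j/2\le t_{j+1}$, we conclude that $\tau_{N+1}(t_j+T_j/2)\le jS+\frac34$ for $0\le j\le k$. For $j=k+1$ the required bound follows from $\tau_{N+1}\le(k+1)S+2\delta$.

\medskip\noindent\emph{(iii) Proof of \eqref{eq:C1}.} For a profile from stage $i$, set $\Lambda=y'+\gamma\beta y$, computed with its own clock. By Lemma \ref{lem:profile}(a), $\Lambda\le(3\gamma\beta+1/M)y$ for $t\ge t_0=M$. For $t\ge t_i$ we have $\tau\ge iS-1$, and so
\begin{equation}\label{eq:late}
\Lambda\le CR/T_i\qquad\text{on }[t_i,T].
\end{equation}
On $[t_j,t_{j+1}]$ with $j<i$ we have $\beta\le e^{2S+2}\beta_{j+1}$. Using \eqref{eq:past}, we get
\begin{equation}\label{eq:early}
\Lambda\le C_Se^{-S(i-j)}\gamma/M\qquad\text{on }[t_j,t_{j+1}].
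\end{equation}
For $j=-1$ we have also used $y'(t)\le Cy'(t_0)$, which holds because $my'$ increases and $0\le\tau\le1$ on $[0,t_0]$.

For $0\le j\le k$ and $t\ge t_j$ we have $1/T_j\le C\gamma_N/M$. Summing \eqref{eq:late} and \eqref{eq:early} over the stages gives $\sum_{n\le N}\delta\Lambda_n\le C_S\gamma_N/M$, where $\Lambda_n$ is the supremum of $\Lambda$ over the profiles of $\tau_n$. Moreover $|y''|\le2\gamma\Lambda$ by \eqref{eq:ode}. Therefore \eqref{eq:incr} and \eqref{eq:sum} yield
\[
0\le\tau_{N+1}'\le C_S\gamma_N/M,\qquad |\tau_{N+1}''|\le C_S\gamma_N^2/M+O_{S,M}(\delta)\gamma_N^2 .
\]
These imply \eqref{eq:C1}.

\medskip\noindent\emph{(iv) The lower bounds in \eqref{eq:C2}.} Those with $j\le k$ are inherited from $\tau_N$. Suppose that $\tau_{N+1}$ has stage $k+1$. By \eqref{eq:late}, $\tau_{N+1}'\le CSR/T_k$ on $[t_k,T]$. Hence $\tau_{N+1}(T)-\tau_{N+1}(t_{k+1})\le CS^3e^{-S/2}\le1$.
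\end{proof}

\section{A cut-off argument}\label{sec:cutoff}

We say that a marked solution is \emph{controlled at length $r$} if its clock is admissible and, on $[0,T]$,
\begin{gather}
\nrm{\nb u}_{L^\infty}\le2\eps\gamma,\qquad \nrm{\nb a}_{L^\infty}\le2\eps\gamma^2,\qquad \nrm{\nb\sigma}_{L^\infty}\le1.01\gamma^2,\label{eq:H1}\\
\nrm{\rho-1}_{L^\infty}\le\eps,\qquad \nrm{a}_{L^\infty}\le1.44g_0,\qquad |q-1|\le0.01,\label{eq:H2}\\
r\big(\gamma\nrm{\nb^3u}_{L^2}+\nrm{\nb^3a}_{L^2}+\nrm{\nb^3\sigma}_{L^2}\big)\le\delta^2\gamma^2P^{0.9},\qquad r\gamma(T)^2\le\delta^2g_0P(0).\label{eq:H3}
\end{gather}

\begin{proposition}\label{prop:step}
Let $(\rho,u)$ be controlled at length $r$. Then there is a marked solution $(\tilde\rho,\tilde u)$ on $[0,T]$, with the same $\rho_0$, $x_*$ and $g_0$, such that $\tilde u_0-u_0$ is supported in $\{|x-x_*|\le2g_0\}$ and the following hold.
\begin{enumerate}
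\item[(a)] The clocks $\tau$ and $\tilde\tau$ satisfy \eqref{eq:incr} for an average $\bar y$ of profiles of $\tau$.
\item[(b)] $\nrm{\tilde a\circ\Phi-a}_{L^\infty}\lesssim r\delta\gamma^2$.
\item[(c)] Let $(f,i)$ be one of $(u,1)$, $(a,2)$, $(\sigma,2)$. Then, with $K$ depending only on $S$ and $M$,
\begin{gather}
r^{-2}\nrm{\tilde f-f}_{L^2}+r\nrm{\nb^3\tilde f}_{L^2}\le K\delta\gamma^iP^{0.9},\label{eq:high}\\
\nrm{\nb\tilde f}_{L^\infty}\le\max\big\{\nrm{\nb f}_{L^\infty}+K\delta^2\gamma^iP^{0.9},\ |\nb f(x_*(t))|+K\delta^{3/4}\gamma^i\big\}.\label{eq:sup}
\end{gather}
\end{enumerate}
\end{proposition}

Replace $(\rho,u,g_0)$ by $(\rho(t,rx),\,u(t,rx)/r,\,g_0/r)$. This preserves \eqref{eq:IE}, $\tau$ and $q$, and $a$ and $\sigma$ scale like $u$. So we take $r=1$ for the rest of this section.

\subsection{The linear estimate}

We use the norms
\[
\nrm{f}^2=\nrm{f}_{L^2}^2+\nrm{\nb^3f}_{L^2}^2,\qquad \nrm{f}_*^2=\nrm{f}_{\dot H^{-1}}^2+\nrm{\nb^2f}_{L^2}^2,\qquad |f|_\sharp=\nrm{\nb^2f}_{L^8}+\nrm{\nb^3f}_{L^2}.
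\]
By Plancherel's theorem, $\nrm{b}^2=\nrm{\dv b}_*^2+\nrm{\curl b}_*^2$. We have $\{f,h\}=-\curl(h\nb f)$. Together with the Leibniz rule and the embeddings of $H^3$ in $W^{1,\infty}$ and $W^{2,8/3}$, this gives
\begin{equation}\label{eq:bracket}
\begin{aligned}
\nrm{\textstyle\sum_j\{f_j,h_j\}}_*&\le\big(\nrm{\nb f}_{L^\infty}+C|f|_\sharp\big)\nrm{h},\\
\nrm{fh}&\le\big(\nrm{f}_{L^\infty}+C\nrm{\nb f}_{L^\infty}+C|f|_\sharp\big)\nrm{h}.
\end{aligned}
\end{equation}
It will matter that the leading constants equal $1$.

Recall the Gagliardo--Nirenberg inequality $\nrm{\nb^2f}_{L^8}\le C\nrm{\nb f}_{L^\infty}^{1/4}\nrm{\nb^3f}_{L^2}^{3/4}$. The Moser product estimate and \eqref{eq:H2} give $\nrm{\nb^3(\rho a)}_{L^2}\le C\nrm{\nb^3a}_{L^2}+C\nrm{\nb^3\sigma}_{L^2}$. Hence \eqref{eq:H1}--\eqref{eq:H3} imply
\begin{equation}\label{eq:coef}
\begin{gathered}
\gamma|u|_\sharp+|a|_\sharp+|\sigma|_\sharp+|\rho a|_\sharp\le C\delta^{3/2}\gamma^2P^{0.6},\\
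\nrm{\nb\rho}_{L^\infty}+|\rho|_\sharp\le C\delta^2P,\qquad \nrm{\nb(\rho a)}_{L^\infty}\le1.46\gamma^2 .
\end{gathered}
\end{equation}

\begin{lemma}\label{lem:linear}
For all vector fields $\xi,v,b\in H^3$,
\begin{equation}\label{eq:lin}
\nrm{b}\le1.5\gamma^2\nrm{\xi}+C\eps\gamma\nrm{v}+2\nrm{\calL(\xi,v,b)}_* ,
\end{equation}
where $\nrm{\calL}_*=\nrm{\calL_1}_*+\nrm{\calL_2}_*$. Moreover, $\frac{d}{dt}\nrm{h}\le\nrm{Dh}+C\eps\gamma\nrm{h}$ for smooth $h$.
\end{lemma}

\begin{proof}
By \eqref{eq:bracket} and \eqref{eq:coef}, we have $\nrm{\curl((\rho-1)b)}_*\le2\eps\nrm{b}$, and therefore
\begin{align*}
\nrm{\curl b}_*&\le\nrm{\calL_1}_*+(1.46+\eps)\gamma^2\nrm{\xi}+2\eps\nrm{b},\\
\nrm{\dv b}_*&\le\nrm{\calL_2}_*+C\eps\gamma^2\nrm{\xi}+C\eps\gamma\nrm{v}.
\end{align*}
Adding these proves \eqref{eq:lin}. The second assertion is the transport estimate, since $\dv u=0$ and $\nrm{[\nb^3,u\cdot\nb]h}_{L^2}\le C(\nrm{\nb u}_{L^\infty}+|u|_\sharp)\nrm{h}$.
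\end{proof}

\subsection{Proof of Proposition \ref{prop:step}}

\emph{(i) The layer.} Fix a smooth $\phi\ge0$ with integral $1$, compactly supported in the set where $1<\kappa_1<2$ and $\kappa_1<\kappa_2<\sqrt2\kappa_1$. Let $k$ be the stage of $\tau$, and put
\[
\ell_1=\kappa_1(R/M)e^{kS},\qquad \ell_2=\kappa_2e^{-kS}.
\]
Then $\lambda=\ell_2^2/\ell_1^2\in[\lambda_k,2\lambda_k]$. Let $y_\lambda$ be the corresponding profile, with the function $q$ of our solution. Writing $z=x-x_*(t)$, define
\begin{equation}\label{eq:layer}
\psi=\delta\int\phi(\kappa)\,y_\lambda(t)\,\frac{\sin(\ell_1e^{-\tau}z_1)\sin(\ell_2e^{\tau}z_2)}{\ell_1\ell_2}\,d\kappa ,
\end{equation}
and
\[
\xi^0=(\rd_2\psi,-\rd_1\psi),\qquad v^0=D^\natural\xi^0,\qquad b^0=D^\natural v^0 .
\]
By Lemma \ref{lem:wave}, $\calL^\natural(\xi^0,v^0,b^0)=0$. Also $\rd_1\xi^0_1(t,x_*(t))=\delta\bar y$, where $\bar y=\int\phi\,y_\lambda\,d\kappa$.

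In the variables $((R/M)e^{kS-\tau}z_1,\,e^{\tau-kS}z_2)$, the function $\psi$ is the Fourier transform of a smooth function with fixed compact support. Its Schwartz seminorms, and those of its first two time derivatives, are bounded by Lemma \ref{lem:profile}(b). By \eqref{eq:geom}, returning to the variable $z$ costs a factor $\lesssim P^{-\eps}$ for each derivative or weight. So, with $|h|_{\mathcal S}=\sum_{j\le4}\sup(1+|z|)^4|\nb^jh|$,
\begin{equation}\label{eq:size}
|\xi^0|_{\mathcal S}+\gamma^{-1}|v^0|_{\mathcal S}+\gamma^{-2}|b^0|_{\mathcal S}\lesssim\delta P^{0.92-C\eps}\le\delta P^{0.9}.
\end{equation}

Morrey's inequality gives $|\nb(f-f^\natural)|\le C|f|_\sharp|z|^{3/4}$ and $|f-f^\natural|\le C|f|_\sharp|z|^{7/4}$. Consequently
\[
\nrm{\{f-f^\natural,h\}}_*+\nrm{(f-f^\natural)\nb h}+\nrm{(f-f^\natural)h}\le C|f|_\sharp|h|_{\mathcal S}.
\]
We apply this with $f=u,\,a,\,\rho a,\,\rho$, and recall that $\rho=1$ at $x_*(t)$. By \eqref{eq:coef} and \eqref{eq:size},
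\begin{equation}\label{eq:res}
\gamma\nrm{D\xi^0-v^0}+\nrm{Dv^0-b^0}+\nrm{\calL(\xi^0,v^0,b^0)}_*\lesssim\delta^2\gamma^2P^{3/2}.
\end{equation}

\medskip\noindent\emph{(ii) The new solution.} Since $y_\lambda(0)=0$, we have $\xi^0(0)=0$, and $v^0(0)$ is divergence-free with stream function $\rd_t\psi(0)$. Multiply this stream function by a fixed radial cut-off in the variable $z/g_0$, equal to $1$ for $|z|\le g_0$ and to $0$ for $|z|\ge2g_0$. Let $\tilde u_0-u_0$ be the resulting velocity. It has the required parity.

Let $(\tilde\rho,\tilde u)$ be the local solution with data $(\rho_0,\tilde u_0)$. Define $\xi,v,b$ as in Section \ref{sec:expansion}, and set
\[
E=\xi-\xi^0,\qquad V=v-v^0,\qquad B=b-b^0,\qquad \mathcal N=\gamma^{-1}\nrm{V}+\tfrac54\nrm{E}.
\]
By \eqref{eq:size} and \eqref{eq:H3}, $\mathcal N(0)\lesssim g_0^{-1}\delta P(0)^{0.9}\le\delta^2P(0)^{3/2}$.

Consider an initial time interval on which $\mathcal N\le\delta P^{0.9}$. There $\nrm{\xi}+\gamma^{-1}\nrm{v}\lesssim\delta P^{0.9}$. By \eqref{eq:bracket},
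\[
\nrm{\calQ}_*\le C\big(\nrm{\xi}\nrm{b}+\nrm{v}^2\big).
\]
We combine Lemma \ref{lem:diff} with \eqref{eq:lin} and absorb the term $\nrm\xi\nrm b$. This gives $\nrm{b}\lesssim\delta\gamma^2P^{0.9}$, and hence $\nrm{\calQ}_*\lesssim\delta^2\gamma^2P^{1.8}$.

Next, apply \eqref{eq:lin} to the identity $\calL(E,V,B)=\calQ-\calL(\xi^0,v^0,b^0)$. Using \eqref{eq:res},
\[
\nrm{B}\le1.5\gamma^2\nrm{E}+C\eps\gamma\nrm{V}+K\delta^2\gamma^2P^{3/2}.
\]
We have $DE=V$ and $DV=B$ up to the errors in \eqref{eq:res}. Since $1.5<(5/4)^2$ and $\gamma'\ge0$, the transport estimate yields
\[
\mathcal N'\le1.3\gamma\,\mathcal N+K\delta^2\gamma P^{3/2}.
\]
As $P'=\gamma P$ and $3/2>1.3$, integration gives
\begin{equation}\label{eq:error}
\nrm{E}+\gamma^{-1}\nrm{V}+\gamma^{-2}\nrm{B}\lesssim\delta^2P^{3/2}.
\end{equation}
For small $\delta$ this improves the assumption on $\mathcal N$. So \eqref{eq:error} holds as long as the solution exists in $[0,T]$.

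The map $\Phi$ preserves area and $\nrm{\xi}$ is small. The chain rule and the inequality $\nrm{\nb^2f}_{L^4}^2\le C\nrm{\nb f}_{L^\infty}\nrm{\nb^3f}_{L^2}$ therefore give
\[
\nrm{\nb^3(f\circ\Phi^{-1})}_{L^2}\le C\nrm{\nb^3f}_{L^2}+C\nrm{\nb f}_{L^\infty}\nrm{\xi},\qquad \nrm{f\circ\Phi^{-1}-f}_{L^2}\le\nrm{\nb f}_{L^\infty}\nrm{\xi}.
\]
With \eqref{eq:compose}, these prove \eqref{eq:high}. In particular the $H^3$ norm of the new solution stays bounded, so it exists on all of $[0,T]$ by Theorem \ref{thm:lwp}. The bound on $b$ proves (b).

\medskip\noindent\emph{(iii) The Lipschitz norms.} By \eqref{eq:size} and \eqref{eq:error}, the quantity $|\nb\xi|+\gamma^{-1}|\nb v|+\gamma^{-2}|\nb b|$ is $\lesssim\delta$ everywhere, and $\lesssim\delta^2P^{0.9}$ for $|z|\ge1/\delta$. Differentiating \eqref{eq:compose}, we get the same two bounds for $\gamma^{-i}|(\nb\tilde f)\circ\Phi-\nb f|$. For $|z|\le1/\delta$, Morrey's inequality and \eqref{eq:coef} give $|\nb f-\nb f(x_*(t))|\le C\delta^{3/4}\gamma^i$. This proves \eqref{eq:sup}.

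\medskip\noindent\emph{(iv) The clock.} Let $\theta(t)=\rd_1\xi_1(t,x_*(t))$. The Jacobians of $X$, $\tilde X$ and $\Phi$ are diagonal on the mirror, so $\tilde\tau=\tau+\log(1+\theta)$. At the marked particle,
\[
\theta'=\rd_1v_1-\tau'\theta,\qquad (\rd_1v_1)'=\rd_1b_1-\tau'\rd_1v_1 .
\]
The same identities hold for $(\xi^0,v^0,b^0)$, with $\delta\bar y$ in place of $\theta$. By \eqref{eq:C1}, \eqref{eq:size} and \eqref{eq:error},
\[
|\rd_t^j(\tilde\tau-\tau-\delta\bar y)|\lesssim\delta^2\gamma^jP^{3/2},\qquad j=0,1,2 .
\]
Since $\bar y'\gtrsim\gamma P^{1.05}$ by Lemma \ref{lem:profile}(b), this implies \eqref{eq:incr} for small $\delta$. \qed

\section{Finite time singularity formation}\label{sec:blowup}

\subsection{The first solution}

There is no gravity in \eqref{eq:IE}, so the fluid has to supply the acceleration itself. We place a thin stratified slab in a slow cellular flow.

\begin{lemma}\label{lem:base}
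For every $\eta\in(0,\eps)$ there is a marked solution on $[0,T]$ with $\rho_0-1,u_0\in C_c^\infty$ and $g_0\le1$, such that
\begin{gather*}
0\le\tau'\le M^{-2},\qquad |\tau''|\le M^{-2},\qquad \nrm{\nb u}_{L^\infty}+\nrm{\nb a}_{L^\infty}\le\eps,\qquad \nrm{\nb\sigma}_{L^\infty}\le1.005,\\
\nrm{\rho-1}_{L^\infty}\le\eta,\qquad \nrm{a}_{L^\infty}\le1.43g_0,\qquad |q-1|\le0.005 .
\end{gather*}
\end{lemma}

\begin{proof}
\emph{(i) The carrier flow.} Let $\chi$ be a smooth, even, compactly supported function with $0\le\chi\le1$ and $\chi=1$ near $0$. Let $U$ solve the homogeneous Euler equations with data
\[
U_0=(\rd_2\Psi,-\rd_1\Psi),\qquad \Psi=\chi_L\sin x_1\sin x_2,\qquad \chi_L=\chi(|x|/L).
\]
Put $\Pi=-\frac14(\cos2x_1+\cos2x_2)$. Then $U_0\cdot\nb U_0=\nb(\chi_L^2\Pi)+O(1/L)$ in the norm $\nrm{\hat f}_{L^1}$. The operator $\nb\Delta^{-1}\dv$ is bounded in this norm. So the initial acceleration is
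\[
\tfrac12\chi_L^2(\sin2x_1,\sin2x_2)+O(1/L),
\]
uniformly in $x$. Let $x_*=(0,\pi/4)$, and let $g$ be the vertical acceleration at $x_*$ at time $0$. Fix $L$ so large that the initial acceleration is bounded by $1.42g$. Note that $\rd_1U_1(0,x_*)=1/\sqrt2>0$.

Set $\bar u=\mu U(\mu t,x)$ and $g_0=\mu^2g$. Denote the acceleration, pressure, flow and clock of $\bar u$ by $\bar a,\bar p,\bar X,\bar\tau$, and define $\bar q$ as in Definition \ref{def:marked}. Fix $\mu$ so small that on $[0,T]$ the asserted bounds on $\tau,u,a,q$ hold strictly for $\bar u$, and $|\nb\bar X^{-1}-I|\le0.001$.

\medskip\noindent\emph{(ii) The slab.} In the rest of this proof, constants may depend on $\bar u$ but not on the small parameter $d$. Choose $\varphi\in C_c^\infty(\bbR)$ with $\varphi'(0)=0$ and $\varphi''(0)=\sup|\varphi''|=1$. Put
\[
\Sigma_0=d^2\varphi\Big(\frac{x_2-\pi/4}{d}\Big)\chi\Big(\frac{x_1}{\sqrt d}\Big),\qquad \Sigma=\Sigma_0\circ\bar X^{-1},\qquad \bar\sigma=(\rd_2\Sigma_0)\circ\bar X^{-1},\qquad \bar\rho=1+\frac{\bar\sigma}{g_0}.
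\]
Then $|\nb\bar\sigma|\le1.002$ for small $d$. On the support of $\Sigma$ we have $\bar a/g_0=\bar qe_2+O(\sqrt d)$ and $\nb\Sigma=e^{\bar\tau}\bar\sigma e_2+O(d^{3/2})$. Hence
\[
F:=\bar\rho\bar a+\nb(\bar p-\bar qe^{-\bar\tau}\Sigma)=\bar\sigma\bar a/g_0-\bar qe^{-\bar\tau}\nb\Sigma
\]
satisfies $|\nb^jF|=O(d^{3/2-j})$, and its support has measure $O(d^{3/2})$.

Let $(\rho,u)$ be the solution with the same data as $(\bar\rho,\bar u)$. The differences $w=u-\bar u$ and $\varsigma=\sigma-\bar\sigma$ vanish initially. For some pressure $\pi$ they satisfy
\[
\rho(\rd_tw+u\cdot\nb w+w\cdot\nb\bar u)+\nb\pi=-\varsigma\,\bar a/g_0-F,\qquad \rd_t\varsigma+u\cdot\nb\varsigma+w\cdot\nb\bar\sigma=0 .
\]
Rescale as in Section \ref{sec:cutoff}, with $r=d$. Then $\nrm{F}_{H^4}=O(d^{1/4})$. The coefficients $\nb\bar u$, $\nb\bar\sigma$ and $\bar a/g_0$ are bounded in $W^{4,\infty}$. As long as $\nrm{(w,\varsigma)}_{H^4}\le1$, multiplication by $1/\rho-1$ has norm $O(d)$ on $H^4$.

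Divide the first equation by $\rho$ and take the divergence. Using $\dv(\bar u\cdot\nb w)=\dv(w\cdot\nb\bar u)$ and $\dv(w\cdot\nb w)=\operatorname{tr}(\nb w)^2$, we get
\[
\nrm{\nb\pi}_{H^4}=O\big(\nrm{(w,\varsigma)}_{H^4}+d^{1/4}\big).
\]
The $H^4$ energy estimate and Gronwall's inequality now show that the solution exists on $[0,T]$, and that $w$, $\varsigma$ and $a-\bar a$ are $O(d^{1/4})$ in $H^4$.

In the original variables, these three differences tend to zero in $C^1$ as $d\to0$. By \eqref{eq:jet}, $\tau\to\bar\tau$ in $C^2$. All the assertions follow for small $d$.
\end{proof}

\subsection{The iteration}

Let $(\rho^{(0)},u^{(0)})$ be given by Lemma \ref{lem:base}. Its clock is admissible, of stage $0$. Choose $r_0\le1$ so small that \eqref{eq:H3} holds, and set $r_n=\delta^{2n}r_0$. We obtain the $(n+1)$-st solution from the $n$-th by Proposition \ref{prop:step} with $r=r_n$. This requires the following fact.

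\begin{lemma}\label{lem:induction}
The $n$-th solution is controlled at length $r_n$, and $r_n\gamma_n(T)^2\le2^{-n}\delta^2g_0P_n(0)$.
\end{lemma}

\begin{proof}
Assume this for $n\le N$. By Propositions \ref{prop:step}(a) and \ref{prop:clock}, $\tau_{N+1}$ is admissible, and
\[
\gamma_N\le\gamma_{N+1}\le2\gamma_N,\qquad P_N\le2P_{N+1}.
\]
Since $r_{N+1}=\delta^2r_N$, the stated bound on $r_{N+1}$ follows. So does the first inequality in \eqref{eq:H3}, by \eqref{eq:high}.

By Proposition \ref{prop:step}(b), the total change in $\nrm{a}_{L^\infty}/g_0$ and in $q$ is $\lesssim\sum_n2^{-n}\delta^3$. The range of the density does not change. Hence \eqref{eq:H2} holds.

Finally, iterate \eqref{eq:sup} and use \eqref{eq:sum}. For $(f,i)=(u,1),(a,2),(\sigma,2)$ we obtain
\[
\nrm{\nb f^{(N+1)}}_{L^\infty}\le\max\Big\{\nrm{\nb f^{(0)}}_{L^\infty},\ \max_{n\le N}\big|\nb f^{(n)}(x^{(n)}_*(t))\big|\Big\}+CK\delta^{3/4}\gamma_N^i .
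\]
By \eqref{eq:jet} and \eqref{eq:C1}, the values at the marked particles are at most $1.5\eps\gamma_N$, $1.5\eps\gamma_N^2$ and $\gamma_N^2$, respectively. This gives \eqref{eq:H1}.
\end{proof}

\subsection{Proof of Theorems \ref{thm:A} and \ref{thm:B}}

Set $\alpha=\delta/(10\log(1/\delta))$, so that $r_n^{-\alpha}=r_0^{-\alpha}e^{n\delta/5}$. This exponent does not depend on $\eta$. From now on, implicit constants may also depend on $\delta$ and on the first solution.

\medskip\noindent\emph{(i) Convergence.} By \eqref{eq:C2}, $\gamma_n(t)\lesssim(T-t)^{-1}$ uniformly in $n$. We interpolate between the two bounds in \eqref{eq:high}, and use \eqref{eq:H3} and the last inequality in \eqref{eq:sum}. This gives
\begin{equation}\label{eq:cauchy}
\nrm{f^{(n+1)}-f^{(n)}}_{H^{2+\alpha}}\lesssim r_n^{-\alpha}\gamma_n^2P_n^{0.9}\lesssim\frac{e^{-n\delta/40}}{(T-t)^{3}},\qquad f=u,\,a,\,\sigma .
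\end{equation}
So the sequence converges in $C([0,T'];H^{2+\alpha})$ for each $T'<T$. Its limit $(\rho,u)$ solves \eqref{eq:IE} on $[0,T)$, with $\nb p=-\rho a$. It is the solution given by Theorem \ref{thm:lwp}.

\medskip\noindent\emph{(ii) The data.} The initial density is that of Lemma \ref{lem:base}, and $u_0$ has compact support. Apart from the fixed cut-off, the $n$-th term of the initial stream function is $r_n^2\psi_n((x-x_*)/r_n)$, where $\psi_n$ is the function $\rd_t\psi(0)$ from \eqref{eq:layer}. We have $P_n(0)\gtrsim2^{-n}$. Hence, by Lemma \ref{lem:profile}(b), each Schwartz seminorm of $\psi_n$ of order $j$ is $O_j(2^{Cjn})$. Since $r_n=\delta^{2n}r_0$, the series converges in $C^\infty$ away from $x_*$.

\medskip\noindent\emph{(iii) The singularity.} The stage of $\tau_n$ tends to infinity. So the clock $\tau$ of the limit satisfies \eqref{eq:C2} for every $j$, and $\gamma$ is comparable to $(T-t)^{-1}$. Passing to the limit in \eqref{eq:jet}, \eqref{eq:H1} and \eqref{eq:H2}, we get
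\[
\gamma^2\le g_0\nrm{\nb\rho}_{L^\infty}\le1.01\gamma^2,\qquad \nrm{\nb u}_{L^\infty}\le2\eps\gamma,\qquad \nrm{\nb p}_{L^\infty}\le2g_0 .
\]
These are the pointwise bounds of Theorem \ref{thm:B}. They show that $T$ is the maximal time of existence.

\medskip\noindent\emph{(iv) The vorticity.} By \eqref{eq:cauchy}, $\nrm{u}_{H^{2+\alpha}}\lesssim(T-t)^{-3}$, and $\nrm{u}_{L^2}$ is bounded by conservation of energy. The standard logarithmic estimate for the Biot--Savart law then gives
\[
\tau(t)\le\int_0^t\nrm{\nb u}_{L^\infty}dt'\lesssim1+\int_0^t\nrm{\omega(t')}_{L^\infty}\log\Big(e+\frac1{T-t'}\Big)dt' .
\]
If $\nrm{\omega}_{L^\infty}$ were integrable on $[0,T)$, the right side would be $o(\log\frac1{T-t})$ as $t\to T$. This contradicts $\tau(t)=2\log\frac1{T-t}+O(1)$.

\medskip\noindent\emph{(v) Smallness.} Lemma \ref{lem:base} makes $\nrm{\rho_0-1}_{L^\infty}$ as small as we wish. The equations are invariant under
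\[
(\rho,u)\mapsto\big(\rho(\mu t,x/L),\ \mu L\,u(\mu t,x/L)\big).
\]
Taking $L$ large makes $\rho_0-1$ small in $C^m$. Taking $\mu$ small afterwards makes $u_0$ small in $H^{2+\alpha}$. This completes the proof of both theorems. \qed

\end{document}
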